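\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BN{\mathbb N}\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}
\def\BR{\mathbb R}\def\BC{\mathbb C}
\def\calI{\mathcal I}\def\calK{\mathcal K}\def\calV{\mathcal V}
\def\calS{\mathcal S}\def\calR{\mathcal R}\def\calA{\mathcal A}
\def\bF{\mathbf F}\def\bI{\mathbf I}\def\bE{\mathbf E}
\def\la{\langle}\def\ra{\rangle}\def\ti{\widetilde}\def\tq{\tilde q}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}\def\ord{\operatorname{ord}}
\def\hgt{\operatorname{ht}}

\begin{document}
\title{From multi-dimensional state integrals to $q$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

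\begin{abstract}
We prove that every state integral of Faddeev's quantum dilogarithm with
rational data, in any dimension, is a finite sum of products of $q$-series and
$\tq$-series. No positivity is assumed of the quadratic form. The series are
obtained by summing explicit, and in general divergent, Nahm sums. They converge
in the punctured unit disc and have cyclotomic coefficients with bounded
denominators. For generic parameters the number of terms is the number of
solutions of the gluing equations, and this is optimal for the family of
descendant integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{State integrals and their factorization}

Quantum Topology attaches to a triangulated 3-manifold the integral of a product
of quantum dilogarithms against a Gaussian \cite{Hi,DGLZ,AK}. Garoufalidis and
Kashaev \cite{GK} proved that
$$
\calI_{A,B}=\int_{\BR+i\epsilon}\Phi_b(x)^Be^{-A\pi ix^2}dx,\qquad B>A>0,
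$$
is a finite sum of products of a $q$-series and a $\tq$-series. They offered
this as one case of a principle, familiar to experts, for all dimensions. In
physics the principle is the factorization into holomorphic blocks \cite{BDP}.

It has since been proved for the descendant integrals of the $4_1$, $5_2$ and
$(-2,3,7)$ knots \cite{GGM,GZ,AGL}, for the one-dimensional integrals of the
generalized $q$-hypergeometric equation \cite{GW}, and for the closed manifold
$4_1(-1,2)$ \cite{Wh}; see \cite{GRW} for recent work on related cocycles. The
general case is recorded as an expectation in \cite[Sec.~2.1]{AGL}, and we know
of no proof of it. The residue theorem does not suffice, because the sums of
residues can diverge (Section \ref{sub.ex}). We prove the general case.

Let $\Re b>0$ and $\Im b>0$. Put $q^s=e^{2\pi isb^2}$,
$\tq^s=e^{-2\pi isb^{-2}}$, $c_b=\frac i2(b+b^{-1})$ and
$\Omega=ib\BZ+ib^{-1}\BZ$, and let $\BN=\{0,1,\dots\}$. Faddeev's function
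\cite{Fa} is
$$
\Phi_b(x)=\frac{(-q^{1/2}e^{2\pi bx};q)_\infty}
{(-\tq^{1/2}e^{2\pi x/b};\tq)_\infty}.
$$
We write a vector $u=(y,p)\in\BC^{2N}$ also as $N$ pairs $u_j=(y_j,p_j)$. Set
$\omega(u,u')=p\cdot y'-p'\cdot y$ and
\begin{equation}\label{eq.rho}
(\rho(u)f)(x)=e^{2\pi ip\cdot(x-y/2)}f(x-y),\qquad
\rho(u)\rho(u')=e^{\pi i\omega(u,u')}\rho(u+u').
\end{equation}
Fix {\em any} rational $N\times d$ matrix $M$ of rank $d$ and {\em any} rational
symmetric $d\times d$ matrix $Q$. Let
$\la f\ra=\int_{\BR^d}f(Mx)e^{-\pi ix^TQx}dx$ and $\Psi=\Phi_b^{\otimes N}$. The
{\em state integral} is
\begin{equation}\label{eq.I}
\calI(u)=\la\rho(u)\Psi\ra=e^{-\pi ip\cdot y}\int
\prod_{j=1}^N\Phi_b\big((Mx)_j-y_j\big)\,e^{-\pi ix^TQx+2\pi ip\cdot Mx}\,dx .
\end{equation}
Factors $1/\Phi_b$ are covered by the inversion relation \eqref{eq.inv}. Up to
elementary factors, the integrals attached to triangulations have this form; see
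for instance \cite{BW}.

Call $u$ {\em convergent} if \eqref{eq.I} converges absolutely on some contour
$\BR^d+i\epsilon$ on which all arguments of $\Phi_b$ have imaginary part less
than $\Im c_b$. These integrals are the values of one meromorphic function
$\calI$ on $\BC^{2N}$ (Proposition \ref{prop.I}). Its {\em descendants} are
defined, using \eqref{eq.rho}, by
$$
\calI_{w,w'}(u)=\la\rho(u)\rho(ibw)\rho(ib^{-1}w')\Psi\ra,
\qquad w,w'\in\BZ^{2N}.
$$
The functional $\la\cdot\ra$ is invariant under $\rho(\Lambda)$, where $\Lambda$
is the rational Lagrangian subspace
$$
\Lambda=\{(Mx,p)\in\BR^{2N}: M^Tp=Qx\},\qquad \Lambda_\BZ=\Lambda\cap\BZ^{2N}.
$$

The series are built from the following table, in which $(q)_m=(q;q)_m$.
$$
\begin{array}{c|cccc}
k&v_k&f_k&a^k_m(q)&\psi^k(x)\\ \hline
1&(-1,0)&(0,-1)&q^{m^2/2}/(q)_m&1\\
2&(1,1)&(0,1)&(-q^{1/2})^m/(q)_m&e^{\pi ix^2}\\
3&(0,-1)&(1,0)&1/(q)_m&\delta(x)
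\end{array}
$$
Note that $\omega(f_k,v_k)=1$. For $\kappa\in\{1,2,3\}^N$ put
$$
C_\kappa=\prod_j\BR_{\ge0}v_{\kappa_j},\quad
L_\kappa=\prod_j\BR v_{\kappa_j},\quad
L_{\kappa,\BZ}=\prod_j\BZ v_{\kappa_j},\quad
\Gamma_\kappa=\BZ^{2N}/(\Lambda_\BZ+L_{\kappa,\BZ}).
$$
Let $\calV$ be the finite set of primitive integer vectors on the extreme rays
of the cones $\Lambda\cap C_\kappa$. Fix $\xi\in\BZ^{2N}$ such that
\begin{itemize}
\item[(G1)] $\xi$ lies in no proper subspace of the form
$\Lambda+\operatorname{span}C$, with $C$ a face of some $C_\kappa$;
\item[(G2)] $\omega(v,\xi)\ne0$ for all $v\in\calV$;
\item[(G3)] $\xi\in2(\Lambda_\BZ+L_{\kappa,\BZ})$ whenever $\Gamma_\kappa$ is
finite.
\end{itemize}
A suitable multiple of a generic integer vector will do. Define
$$
\calK=\{\kappa:\xi\in\Lambda+C_\kappa\},\qquad
r=\sum_{\kappa\in\calK}|\Gamma_\kappa|.
$$
Let $\kappa\in\calK$. By (G1), $\BR^{2N}=\Lambda\oplus L_\kappa$. Write
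$u^\kappa$ for the $L_\kappa$-component of $u$; then $\xi^\kappa$ is in the
interior of $C_\kappa$. Put
$$
B_\kappa(u,u')=\omega(u^\kappa,u'),\qquad \ell_\kappa(u)=\omega(u,\xi^\kappa).
$$
Since $B_\kappa(u,u')-B_\kappa(u',u)=\omega(u,u')$, the form $B_\kappa$ induces
a symmetric $\BQ/\BZ$-valued pairing on $\Gamma_\kappa$. It is nondegenerate,
because $B_\kappa(w,\BZ^{2N})\subset\BZ$ forces $w^\kappa\in\BZ^{2N}$.

Let $h=h_\kappa$ have $j$-th pair $\frac12f_3$ if $\kappa_j=3$, and $0$
otherwise. For $m\in\BN^N$ put $\mathbf m=(m_jf_{\kappa_j})_j$ and
$\bar m=\mathbf m+h$. For $\gamma\in\Gamma_\kappa$, and with $B=B_\kappa$,
define the Nahm sum
\begin{multline}\label{eq.F}
\hat F_{\kappa,\gamma}(w;X)=
\sum_{m\in\BN^N,\ w+\mathbf m\in\gamma}\ \prod_ja^{\kappa_j}_{m_j}(q)\;
q^{-\frac12B(w,w)-B(w,\bar m)-\frac12B(\bar m,\bar m)}\\
\times e^{-2\pi iB(w+\mathbf m,h)-2\pi bB(u,w+\bar m)}\,X^{\ell_\kappa(w+\bar m)}.
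\end{multline}
This is a formal Laurent series in $X$: the exponent is an integer by (G3), and
it increases with each $m_j$. Let $n_k$ be the number of $j$ with $\kappa_j=k$,
let $\psi_\kappa=\bigotimes_j\psi^{\kappa_j}$, and put
$$
E_\kappa(u)=\la\psi_\kappa\ra\,e^{-\frac{\pi i}4n_3-2\pi iB(h,h)}
\Big(\frac q{\tq}\Big)^{\frac{n_2-n_3}{24}}e^{\pi iB(u,u)} .
$$
The Gaussian integral $\la\psi_\kappa\ra$ is a nonzero algebraic number; see
Section \ref{sub.asy}. Finally, let
$$
u_z=u-z\xi,\qquad X=e^{-2\pi bz},\qquad \ti X=e^{-2\pi z/b}.
$$

In Section \ref{sub.qdiff} we define the {\em sum} $F_{\kappa,\gamma}(w;X)$ of
\eqref{eq.F} in an admissible direction $z_0$. It is a meromorphic function of
$X$, $q^{1/D}$ and $e^{2\pi bu/D}$ alone, for some integer $D$. Replacing $b$ by
$b^{-1}$, and so $q$ by $\tq^{-1}$, gives a second series, with sum
$\ti F_{\kappa,\gamma}(w;\ti X)$. This is a function of $\ti X$, $\tq^{1/D}$ and
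$e^{2\pi u/(bD)}$ alone.

\begin{theorem}\label{thm.1}
For all $M,Q,b,u,w,w'$ and every admissible $z_0$, we have the identity of
meromorphic functions of $z$
\begin{equation}\label{eq.main}
\calI_{w,w'}(u_z)=\sum_{\kappa\in\calK}E_\kappa(u_z)
\sum_{\gamma,\gamma'\in\Gamma_\kappa}e^{-2\pi iB_\kappa(\gamma,\gamma')}\,
F_{\kappa,\gamma}(w;X)\,\ti F_{\kappa,\gamma'}(w';\ti X).
\end{equation}
For generic $u$ every term is regular at $z=0$, and the infinite matrix
$(\calI_{w,w'}(u))_{w,w'}$ has rank exactly $r$. So no factorization of the
descendants has fewer than $r$ terms.
\end{theorem}

Call $u$ {\em rational} if $u=ibu'+ib^{-1}u''$ with fixed
$u',u''\in\BQ^{2N}$. By a {\em $q$-series} we mean a finite linear combination,
over a cyclotomic field, of elements of $\BZ((q^{1/D}))$ that converge for
$0<|q|<1$.

\begin{theorem}\label{thm.2}
Let $u$ be rational, and let $z_0=2c_b/\mathsf p$ for a sufficiently large prime
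$\mathsf p$.
\begin{itemize}
\item[(a)] All Laurent coefficients of $F_{\kappa,\gamma}(w;e^{-s})$ at $s=0$
are $q$-series, and those of $\ti F_{\kappa,\gamma}(w;e^{-s})$ are $\tq$-series.
\item[(b)] If $u\in c_b\BQ^{2N}$ is convergent, then $F_{\kappa,\gamma}(0;\cdot)$
and $\ti F_{\kappa,\gamma}(0;\cdot)$ are regular at $1$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor.1}
For rational $u$ there are finitely many algebraic numbers $C_k$, $q$-series
$g_k$ and $\tq$-series $\ti g_k$ such that
$$
\calI(u)=\sum_kC_k\,g_k(q)\,\ti g_k(\tq)
$$
for every $b$ for which $u$ is convergent. If $u\in c_b\BQ^{2N}$, then $r$ terms
suffice, and the $g_k$ are the series $F_{\kappa,\gamma}(0;1)$.
\end{corollary}

\begin{remark}\label{rem.r}
The number $r$ counts the solutions
$\mathsf x=(\mathsf x_j',\mathsf x_j'')_j\in(\BC^*)^{2N}$ of the gluing
equations
$$
\mathsf x_j'=1+1/\mathsf x_j'',\qquad \mathsf x^\lambda=c_\lambda\quad
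(\lambda\text{ in a basis of }\Lambda_\BZ)
$$
for generic $c_\lambda$. Indeed, the parallelepipeds $\Delta_\kappa$ of Section
\ref{sub.basis} project to the mixed cells of a regular subdivision in
$\BR^{2N}/\Lambda$, and these have volumes $|\Gamma_\kappa|$. So $r$ is the
mixed volume \cite{HS}, which is the generic number of solutions \cite{Be}.
\end{remark}

\begin{remark}
The individual series depend on $\xi$ and $z_0$, and we do not claim that they
are topological invariants. We also do not prove the extension of
\eqref{eq.main} to a cocycle of $\mathrm{SL}_2(\BZ)$ that is expected in
\cite{GW}.
\end{remark}

We first prove \eqref{eq.main} as an asymptotic expansion when $\Re z\to\infty$.
The two sides satisfy the same difference equations in $q$ and in $\tq$, and a
count of poles then shows that they are equal. The use of resummed solutions and
of the poles of elliptic functions follows the one-dimensional examples of
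Garoufalidis and Wheeler \cite{GW}.

\subsection{$q$-difference equations and summation}\label{sub.qdiff}

A {\em monomial} is a function $\zeta q^se^{2\pi b\,l(u)}$, with $\zeta$ a root
of unity, $s\in\BQ$ and $l$ a rational linear form. Let $\calR$ be the ring
generated by the monomials and the $(1-q^k)^{-1}$, $k\ge1$. Let
$\calS\subset\calR((X))$ be the localization of $\calR[X^{\pm1}]$ at
$1+X\calR[X]$. Write $f^{(j)}$ for the vector with $j$-th pair $f$ and all other
pairs zero. For $w\in\BZ^{2N}$ and $\lambda\in\Lambda_\BZ$ consider the equations
\begin{subequations}\label{eq.rec}
\begin{align}
q^{-\frac12\omega(w,f_3^{(j)})}\phi(w+f_3^{(j)})
&=\phi(w)+q^{-\frac12-\frac12\omega(w,f_1^{(j)})}\phi(w+f_1^{(j)}),
\label{eq.reca}\\
\phi(w+\lambda)&=q^{\frac12\omega(\lambda,w)}e^{2\pi b\,\omega(\lambda,u)}
X^{\omega(\lambda,\xi)}\phi(w),\label{eq.recb}\\
\phi(w)|_{z\to z-ib}&=q^{-\frac12\omega(\xi,w)}e^{\pi b\,\omega(u,\xi)}
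\phi(w+\xi).\label{eq.recc}
\end{align}
\end{subequations}
The shift $z\to z-ib$ sends $(X,\ti X)$ to $(qX,\ti X)$, and $z\to z+ib^{-1}$
sends it to $(X,\tq\ti X)$. From now on $\alpha$ and $\beta$ run over the $r$
pairs $(\kappa,\gamma)$.

\begin{lemma}\label{lem.rec}
{\rm(a)} The functions $w\mapsto\calI_{w,w'}(u_z)$ and
$w\mapsto E_\kappa(u_z)\hat F_{\kappa,\gamma}(w;X)$ satisfy \eqref{eq.rec}.

{\rm(b)} There are vectors $w_\alpha\in\BZ^{2N}$, depending only on $\Lambda$
and $\xi$, and elements $s_\alpha(w)\in\calS$, such that every solution of
\eqref{eq.reca} and \eqref{eq.recb} in an $\calS$-module satisfies
$\phi(w)=\sum_\alpha s_\alpha(w)\phi(w_\alpha)$.

{\rm(c)} Let $\hat\bF=(\hat F_\beta(w_\alpha;X))_{\alpha,\beta}$. The lowest
coefficient of $\det\hat\bF$ is a monomial.
\end{lemma}

For $\alpha=(\kappa,\gamma)$ put $\mu_\alpha=-B_\kappa(\xi,\xi)\in\BZ$. The two
shifts multiply $E_\kappa(u_z)$ by $c_\alpha X^{\mu_\alpha}$ and by
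$\ti c_\alpha\ti X^{-\mu_\alpha}$. Here $c_\alpha$ is a monomial, and
$\ti c_\alpha$ is a monomial with $b$ replaced by $b^{-1}$. Let
$J=\operatorname{diag}(c_\alpha X^{\mu_\alpha})$ and
$\bI(z)=(\calI_{w_\alpha,w_\beta}(u_z))$. By the lemma and \eqref{eq.recc},
\begin{equation}\label{eq.P}
\bI(z-ib)=P\,\bI(z),\qquad \hat\bF(qX)J=P\hat\bF(X)
\end{equation}
for a matrix $P$ over $\calS$. Applying \eqref{eq.recc} at $w_\alpha-\xi$ gives
an inverse of $P$ over $\calS$.

Call a matrix $U$ {\em unipotent} if $U_{\alpha\beta}=\delta_{\alpha\beta}$
whenever $\mu_\alpha\le\mu_\beta$. The next proposition combines the triangular
form of Birkhoff and Guenther \cite{BG} with the summation of Ramis, Sauloy and
Zhang \cite{Sa,RSZ}. We include a proof because we need to follow the dependence
on $q$.

\begin{proposition}\label{prop.sum}
Let $X_0\in\BC^*$ satisfy
\begin{equation}\label{eq.adm}
c_{\alpha\beta}:=(c_\alpha/c_\beta)(-X_0)^{\mu_\alpha-\mu_\beta}\notin q^\BZ
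\qquad\text{whenever }\mu_\alpha>\mu_\beta .
\end{equation}
{\rm(a)} We have $\hat\bF=G\hat U$, with $G$ an invertible matrix of convergent
Laurent series and $\hat U$ unipotent. Put $P_1=G(qX)^{-1}PG$.

{\rm(b)} The equation $U(qX)J=P_1U$ has a unique unipotent solution, meromorphic
in a punctured neighbourhood of $0$, in which each $U_{\alpha\beta}$ with
$\mu_\alpha>\mu_\beta$ has poles only in $X_0q^\BZ$, of order at most
$\mu_\alpha-\mu_\beta$.

{\rm(c)} The matrix $\bF=GU$ is independent of the choice in {\rm(a)} and
extends meromorphically to $\BC^*$. A convergent column of $\hat\bF$ equals the
corresponding column of $\bF$.
\end{proposition}

Call $z_0\in\BQ\Omega\setminus\Omega$ {\em admissible} if \eqref{eq.adm} holds
for $X_0=e^{-2\pi bz_0}$, and its analogue for $(\tq,\ti c_\alpha,-\mu_\alpha)$
holds for $\ti X_0=e^{-2\pi z_0/b}$. For a large prime $\mathsf p$, the point
$2c_b/\mathsf p$ is admissible for generic $u$. It is also admissible, for all
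$b$, for any given rational $u$, since $c_{\alpha\beta}$ is then a root of unity
times a non-integral power of $q$. We define
$$
F_\beta(w;X)=\sum_\alpha s_\alpha(w)\bF_{\alpha\beta}(X),
$$
and we define $\ti\bF=\ti G\ti U$ and $\ti F_\beta$ in the same way.

\subsection{Two examples}\label{sub.ex}

The integral $\calI_{A,B}$ is the case $d=1$, $N=B$, $M=(1,\dots,1)^T$, $Q=A$,
$u=0$. Its gluing equation is $\prod_{j=1}^B(1+c_j\mathsf x)=c\,\mathsf x^A$. So
for $B>A>0$, Corollary \ref{cor.1} gives a factorization with $B$ terms.

The second example shows that divergence cannot always be avoided by the choice
of $\xi$.

\begin{proposition}\label{prop.ex}
For the integral
$$
\int\Phi_b(x_1)\Phi_b(x_2)\,e^{4\pi ix_1x_2+2\pi ip\cdot x}\,dx_1dx_2
$$
we have $r=5$. For every $\xi$, one of the sums \eqref{eq.F}, in $q$ or in
$\tq$, has unbounded terms at every nonzero value of its variable.
\end{proposition}

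\section{Proofs}

\subsection{Three expansions of the quantum dilogarithm}

We use the standard identities \cite[App.~A]{AK}
\begin{equation}\label{eq.inv}
\Phi_b(x)\Phi_b(-x)=(q/\tq)^{\frac1{24}}e^{\pi ix^2},\qquad
\rho(ibf_3)\Phi_b=\big(1+q^{-\frac12}\rho(ibf_1)\big)\Phi_b .
\end{equation}
The second also holds with $b$ replaced by $b^{-1}$. For $m,n\in\BN$ put
$$
x^k_{m,n}=imb+inb^{-1}+\delta_{k3}c_b,\qquad
\psi^k_{m,n}=\varepsilon_k\,a^k_m(q)\,a^k_n(\tq^{-1})\,\rho(x^k_{m,n}f_k)\psi^k,
$$
where $\varepsilon_1=1$, $\varepsilon_2=(q/\tq)^{1/24}$ and
$\varepsilon_3=e^{-\pi i/4}(\tq/q)^{1/24}$.

By Euler's identities and \eqref{eq.inv}, in each horizontal strip we have
$\Phi_b=\sum\psi^1_{m,n}$ for $\Re x\ll0$ and $\Phi_b=\sum\psi^2_{m,n}$ for
$\Re x\gg0$. The poles of $\Phi_b$ are the points $x^3_{m,n}$, and they are
simple. By \cite[Lem.~2.1]{GK} and the modularity of the Dedekind function,
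$2\pi i$ times the residue at $x^3_{m,n}$ is
$\varepsilon_3a^3_m(q)a^3_n(\tq^{-1})$.

The Bargmann transform puts these three expansions on an equal footing. For $f$
of at most exponential growth and $w=(y,p)$, it is the entire function
$$
Vf(w)=\int(\rho(-w)f)(x)\,e^{-\pi x\cdot x}dx
=e^{\pi ip\cdot y}\int f(x)\,e^{-2\pi ip\cdot x-\pi(x-y)\cdot(x-y)}dx .
$$
It satisfies
\begin{equation}\label{eq.V}
V(\rho(u)f)(w)=e^{-\pi i\omega(w,u)}Vf(w-u)
\end{equation}
whenever the shift of contour crosses no pole. In all other cases we take
\eqref{eq.V} as the definition of the left side.

Put $\varphi=V\Phi_b$ and $\varphi^k_{m,n}=V\psi^k_{m,n}$. The latter is the
exponential of a quadratic polynomial. On $\BR^2$, the real part of its
quadratic part is a negative multiple of $\omega(w,v_k)^2$. Since
$\rho(sv_k)\psi^k=\psi^k$,
\begin{equation}\label{eq.eig}
\varphi^k_{m,n}(w+sv_k)=e^{-\pi is\,\omega(w,v_k)+2\pi is\,x^k_{m,n}}
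\varphi^k_{m,n}(w).
\end{equation}
Let $\chi_k(w)=\int_{-\infty}^{v_k\cdot w}e^{-\pi t^2}dt$. This function is
entire, and $1-\chi_k(w)=\chi_k(-w)$.

Fix $T>0$ and work in the tube $|\Im w|\le T$. The letter $c$ denotes constants
that depend on $T$ and $b$ but not on $m,n,H,K$. Implied constants may depend on
all of these. Since $\Im x^k_{m,n}\ge0$, the description above gives, for
every $K$,
\begin{equation}\label{eq.ray}
|\chi_k\varphi^k_{m,n}(w)|\ll e^{c|w|-K\dist(\Re w,\ \BR_{\ge0}v_k)} .
\end{equation}
The same bound holds for $(1-\chi_k)\varphi^k_{m,n}$ with the opposite ray,
except that $c$ then depends on $m$ and $n$.

Let $\varphi^k_H$ and $\psi^k_H$ be the sums of $\varphi^k_{m,n}$ and
$\psi^k_{m,n}$ over $\Re(mb+nb^{-1})<H$. We take $H$ different from all the
numbers $\Re(mb+nb^{-1})$.

\begin{lemma}\label{lem.dec}
For every $K$ and all large $H$, we have
$\varphi-\sum_k\chi_k\varphi^k_H=O(e^{-K|w|})$ in the tube.
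\end{lemma}

\begin{proof}
Write $\Re w=(y,p)$. On $\BR$ we have $|\Phi_b-\psi^1_H|\ll e^{2\pi Hx}$ and
$|\Phi_b-\psi^2_H|\ll e^{-2\pi Hx}$. Hence
$$
|\varphi-\varphi^1_H|\ll e^{2\pi Hy+c|w|},\qquad
|\varphi-\varphi^2_H|\ll e^{-2\pi Hy+c|w|}.
$$
The function $\Phi_b$ is bounded on the line $\Im x=\Im c_b+H$, and it is
$O(1+e^{2\pi H\Re x})$ on the line $\Im x=-H$. Moving the contour to these lines
gives
$$
|\varphi-\varphi^3_H|\ll e^{2\pi Hp+c|w|},\qquad
|\varphi|\ll e^{2\pi H(\max(y,0)-p)+c|w|}.
$$
The open cones $\{y<0\}$, $\{y>0\}$, $\{p<0\}$ and $\{p>\max(y,0)\}$ cover
$\BR^2\setminus0$. Choose closed subcones that still cover it. On each subcone
the corresponding bound is $O(e^{-K|w|})$ for large $H$.

For $k\le3$, the $k$-th cone contains neither $-v_k$ nor any $v_l$ with
$l\ne k$. The fourth contains no $v_l$. So by \eqref{eq.ray} and its variant,
the remaining terms $(1-\chi_k)\varphi^k_H$ and $\chi_l\varphi^l_H$ decay faster
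than any exponential on the subcone in question.
\end{proof}

\subsection{Continuation and asymptotics}\label{sub.asy}

A tempered distribution invariant under $\rho(\Lambda)$ is a multiple of
$\la\cdot\ra$. Indeed, invariance under the vectors $(0,p)\in\Lambda$ makes it a
distribution on $M\BR^d$, and its product with $e^{\pi ix^TQx}$ is then
translation invariant.

By \eqref{eq.V}, the distribution $f\mapsto\int_\Lambda Vf$ is invariant. It is
nonzero, since $Vg>0$ on $\BR^{2N}$ for $g=e^{-\pi x\cdot x}$. So we can scale
the measure on $\Lambda$ by a complex constant to get
\begin{equation}\label{eq.pair}
\la f\ra=\int_\Lambda Vf(\lambda)\,d\lambda
\end{equation}
for all Schwartz functions $f$.

For $\kappa\in\calK$ we have $\Lambda\cap L_\kappa=0$, so the right side of
\eqref{eq.pair} converges for $f=\rho(u)\psi_\kappa$. We use it to define the
left side. The number
$\la\psi_\kappa\ra=\la g\ra\int_\Lambda V\psi_\kappa/\int_\Lambda Vg$ is formed
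from convergent Gaussian integrals with algebraic data, so it is algebraic and
nonzero. Split $u$ along $\Lambda\oplus L_\kappa$ and use \eqref{eq.rho} and the
two invariances. This gives
$\la\rho(u)\psi_\kappa\ra=\la\psi_\kappa\ra e^{\pi iB_\kappa(u,u)}$, and
therefore
\begin{equation}\label{eq.gauss}
\la\rho(u^1)\cdots\rho(u^l)\psi_\kappa\ra=\la\psi_\kappa\ra
\exp\Big(\pi i\sum_aB_\kappa(u^a,u^a)+2\pi i\sum_{a<a'}B_\kappa(u^a,u^{a'})\Big).
\end{equation}

Apply this to the five vectors $u_z$, $ibw$, $ib^{-1}w'$, $ib\bar m$,
$ib^{-1}\bar n$. The part of the exponent that couples $(w,m)$ to $(w',n)$ is
$-2\pi i$ times
\begin{multline*}
B(w,w')+B(w,\bar n)+B(w',\bar m)+B(\bar m,\bar n)\\
\equiv B(w+\mathbf m,w'+\mathbf n)+B(w+\mathbf m,h)+B(w'+\mathbf n,h)+B(h,h)
\pmod\BZ .
\end{multline*}
Hence, as formal series in $X$ and $\ti X$,
\begin{multline}\label{eq.formal}
\sum_{m,n\in\BN^N}\Big\la\rho(u_z)\rho(ibw)\rho(ib^{-1}w')
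\bigotimes_j\psi^{\kappa_j}_{m_j,n_j}\Big\ra\\
=E_\kappa(u_z)\sum_{\gamma,\gamma'}e^{-2\pi iB_\kappa(\gamma,\gamma')}
\hat F_{\kappa,\gamma}(w;X)\,\hat{\ti F}_{\kappa,\gamma'}(w';\ti X).
\end{multline}

For $v=(s_jv_{\kappa_j})_j\in\calV$ put
$\pi_v(u)=\omega(v,u)-c_b\sum_{\kappa_j=3}s_j$.

\begin{proposition}\label{prop.I}
There is a meromorphic function $\calI$ on $\BC^{2N}$ with the following
properties.

{\rm(a)} Its poles lie on the hyperplanes $\pi_v(u)\in ib\BN+ib^{-1}\BN$,
$v\in\calV$. The poles of $z\mapsto\calI(u_z)$ have order at most $N$, and each
horizontal strip contains finitely many.

{\rm(b)} If $u$ is convergent, then $\Im\pi_v(u)<0$ for all $v\in\calV$, and
$\calI(u)$ equals the integral \eqref{eq.I}.

{\rm(c)} Let $\Re z\to+\infty$ with $\Im z$ bounded. Then $\calI_{w,w'}(u_z)$ is
asymptotic to the sum of \eqref{eq.formal} over $\kappa\in\calK$. That is, for
every $K$, long enough partial sums have error $O(e^{-K\Re z})$.
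\end{proposition}

\begin{proof}
Call a smooth function $\phi$ on $\Lambda$ {\em regularizable} if
$\mathsf D\phi$ is Schwartz for some constant-coefficient differential operator
$\mathsf D$ with constant term $1$. Then put $\int\phi=\int\mathsf D\phi$. This
is well defined, because two choices both give $\int\mathsf D_1\mathsf D_2\phi$.
It is linear and translation invariant. If $a\neq0$ and $(\partial_v+a)\phi$ is
regularizable, then so is $\phi$, and $a\int\phi=\int(\partial_v+a)\phi$. We show
that
\begin{equation}\label{eq.reg}
\calI(u)=\int_\Lambda V(\rho(u)\Psi)
=\int_\Lambda e^{-\pi i\omega(\lambda,u)}\prod_j\varphi(\lambda_j-u_j)\,d\lambda
\end{equation}
is defined in this sense off the stated hyperplanes.

(a) Let $|\Im u|<T$ and let $K$ be large. By Lemma \ref{lem.dec},
$\prod_j\varphi(w_j)$ is a finite sum of {\em terms} $\Pi(w)$ of the following
kind. For $j$ in a set $S$, the $j$-th factor is
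$\chi_{\kappa_j}\varphi^{\kappa_j}_{m_j,n_j}$. The other factors are entire and
$O(e^{-K|w_j|})$. Let $C$ be the cone spanned by the $v_{\kappa_j}^{(j)}$,
$j\in S$. By \eqref{eq.ray},
\begin{equation}\label{eq.cone}
|\Pi(w)|\ll e^{c|w|-K\dist(\Re w,C)} .
\end{equation}
Put $\phi_\Pi(\lambda)=e^{-\pi i\omega(\lambda,u)}\Pi(\lambda-u)$. If
$\Lambda\cap C=0$, then \eqref{eq.cone} and Cauchy's estimates show that
$\phi_\Pi$ is Schwartz and that its integral is holomorphic in $u$.

Otherwise $\Lambda\cap C$ contains some $v=(s_jv_{\kappa_j})\in\calV$. By
\eqref{eq.eig},
$$
\Big(\partial_v+2\pi i\Big(\omega(v,u)-\sum_{j\in S}
s_jx^{\kappa_j}_{m_j,n_j}\Big)\Big)\phi_\Pi
$$
is the sum of the expressions in which $\partial_v$ falls on one cutoff $\chi$.
That factor then has Gaussian decay, so each expression is $\phi_{\Pi'}$ for a
term $\Pi'$ with smaller $S$. Induction on $|S|$, together with (G2), proves (a).

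(b) Translation invariance and analytic continuation give
\begin{equation}\label{eq.transl}
\calI(u)=e^{\pi i\omega(\lambda,u)}\calI(u+\lambda),\qquad
\lambda\in\Lambda\otimes\BC .
\end{equation}
The integral \eqref{eq.I} over $\BR^d+i\epsilon$ is
$\la\rho(\lambda)\rho(u)\Psi\ra$, where $\lambda\in\Lambda\otimes\BC$ has first
component $-iM\epsilon$. Also $\pi_v(u+\lambda)=\pi_v(u)$. So we may assume
$\epsilon=0$.

For large real $|s|$ we have $|\Phi_b(s-y)|\asymp e^{2\pi\Im y\max(s,0)}$. So
convergence means that $\Im(y_j+c_b)>0$ for all $j$ and that
\begin{equation}\label{eq.conv}
\sum_j\big(\Im y_j\max((Mx)_j,0)-\Im p_j\,(Mx)_j\big)<0\qquad(0\ne x\in\BR^d).
\end{equation}
These conditions define an open convex set on which the integral is holomorphic.
The set contains the region $-\Im c_b<\Im y_j<\Im p_j<0$. There $\rho(u)\Psi$ is
Schwartz, so \eqref{eq.I} and \eqref{eq.reg} agree by \eqref{eq.pair}. Hence they
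agree on the whole set.

Let $v\in\calV$ have first component $Mx$. Then $\Im\pi_v(u)$ is the left side
of \eqref{eq.conv} minus $\sum_{\kappa_j=3}s_j\Im(y_j+c_b)$, so it is negative.

(c) By \eqref{eq.rho} we may take $w=w'=0$. Suppose that $\Lambda\cap C=0$ and
$\xi\notin\Lambda+C$. Then $\dist(\lambda+s\xi,C)\ge\epsilon_0(|\lambda|+s)$ for
$\lambda\in\Lambda$ and $s\ge0$, with $\epsilon_0>0$ independent of $K$. By
\eqref{eq.cone}, the term contributes $O(e^{(c-\epsilon_0K)\Re z})$.

A term with $\Lambda\cap C\neq0$ was reduced in (a) to terms with
$\Lambda\cap C=0$ and $|S|<N$, with coefficients that stay bounded as
$\Re z\to\infty$. These terms have $\xi\notin\Lambda+C$ by (G1).

Only the terms with $C=C_\kappa$, $\kappa\in\calK$, remain. In these, replace
each $\chi$ by $1$. The error is a sum of products that satisfy \eqref{eq.cone}
for another orthant $C'$ of $L_\kappa$, with $c$ fixed and $K$ arbitrary. Since
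$\Lambda\cap C'=0$ and $\xi\notin\Lambda+C'$, the error decays faster than any
exponential. What is left is a partial sum of \eqref{eq.formal}.
\end{proof}

\subsection{Proof of Lemma \ref{lem.rec}}\label{sub.basis}

(a) For integer vectors, $\rho(ibw)$ commutes with $\rho(ib^{-1}w')$. So
\eqref{eq.reca} follows from \eqref{eq.inv} and the linearity of \eqref{eq.reg}.
Equation \eqref{eq.recb} follows from \eqref{eq.transl}, and \eqref{eq.recc}
from \eqref{eq.rho}.

Comparing coefficients shows that each formal sum $\sum_m\psi^k_{m,0}$ also
satisfies the second equation in \eqref{eq.inv}. Hence the part $n=0$ of
\eqref{eq.formal} satisfies \eqref{eq.rec}. Up to a factor that is independent of
$w$ and invariant under $z\to z-ib$, this part is
$E_\kappa\sum_\gamma e^{-2\pi iB_\kappa(\gamma,w')}\hat F_{\kappa,\gamma}(w)$.
Fourier inversion on $\Gamma_\kappa$ finishes the proof.

(b) We adapt the mixed-cell bases of sparse elimination theory \cite{CE,PS}. Let
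$\Delta$ be the triangle with vertices $0,f_1,f_3$. The form $\omega(\cdot,v_k)$
attains its minimum on $\Delta$ along the edge parallel to $v_k$. So $\ell_\kappa$
attains its minimum on $\Delta^N$ exactly on a product of edges $\Delta_\kappa$.
This is a translate of a fundamental parallelepiped of $L_{\kappa,\BZ}$.

Fix a generic $\delta\in\BR^{2N}$. Each $\gamma\in\Gamma_\kappa$ then contains a
vector $w_{\kappa,\gamma}$, unique modulo $\Lambda_\BZ$, with
$w_{\kappa,\gamma}+\delta\in\Delta_\kappa+\Lambda$. It lies over the interior of
$\Delta_\kappa$. For $K>0$ define
$$
\hgt(w)=\min_{\lambda\in\Lambda}\Big(\omega(\lambda,\xi)
+K\dist(w+\delta+\lambda,\Delta^N)^2\Big).
$$
Then $\hgt(w+\lambda)=\hgt(w)-\omega(\lambda,\xi)$.

At a minimum write $w+\delta+\lambda=a+\nu$, where $a$ is the nearest point of
$\Delta^N$. Define $\eta$ by $\omega(x,\eta)=-2K\nu\cdot x$. Then $a_j$ minimizes
$\omega(\cdot,\eta_j)$ on $\Delta$. The vanishing of the derivative in $\lambda$
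says that $\xi-\eta\in\Lambda$. There are two cases.

Suppose that each $\omega(\cdot,\eta_j)$ is minimal along a whole edge. Then
$\eta\in C_\kappa$ for some $\kappa$. It follows that $\kappa\in\calK$,
$\eta=\xi^\kappa$, $a\in\Delta_\kappa$ and $\nu=O(1/K)$. The image of $\BZ^{2N}$
in $\BR^{2N}/\Lambda$ is discrete. So for large $K$ we have $w\equiv w_\alpha$
modulo $\Lambda_\BZ$ for some $\alpha$.

Otherwise some $a_j$ is a vertex and is the only minimizer. Let $a'$ be another
vertex of $\Delta$, and let $w'=w+(a'-a_j)^{(j)}$. The vector $\nu_j$ is not an
outer normal at $a'$, so $\dist(a'+\nu_j,\Delta)<|\nu_j|$. Hence
$\hgt(w')<\hgt(w)$. Equation \eqref{eq.reca} expresses $\phi(w)$ through the two
values $\phi(w')$, with monomial coefficients.

Now fix a large $R$ and let $\mathcal W$ be the set of $w$ with
$\dist(w+\delta+\Lambda,\Delta^N)\le R$. It is finite modulo $\Lambda_\BZ$. As
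$K\to\infty$, $\hgt(w)/K$ tends to the square of this distance. So for large $K$
the steps $w\to w'$ stay in $\mathcal W$.

Choose representatives for the classes in $\mathcal W$ other than those of the
$w_\alpha$, and let $\vec\phi$ be the vector of values there. Using
\eqref{eq.recb}, we find that $(1-\mathsf A)\vec\phi$ is an
$\calR[X^{\pm1}]$-linear combination of the $\phi(w_\alpha)$. Here every power
$X^k$ in the entry $\mathsf A_{w,w''}$ has $k>\hgt(w'')-\hgt(w)$. The exponents
around any cycle therefore have a positive sum. So
$\det(1-\mathsf A)\in1+X\calR[X]$, which proves (b).

(c) Write $w_\alpha+\delta=a_\alpha+\lambda_\alpha$, with $\lambda_\alpha\in\Lambda$
and $a_\alpha$ in the interior of its parallelepiped. For $\beta=(\kappa,\gamma)$,
the order of $\hat F_\beta(w_\alpha)$ in $X$ is at least
$$
\ell_\kappa(w_\alpha+h_\kappa)\ \ge\ \omega(\lambda_\alpha,\xi)+
\Big(\min_{\Delta^N}\ell_\kappa+\ell_\kappa(h_\kappa-\delta)\Big).
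$$
The right side is a function of $\alpha$ plus a function of $\beta$. The order
equals it exactly when $a_\alpha\in\Delta_\kappa$ and the term $m=0$ is present,
that is, when $\alpha=\beta$. So the lowest term of the determinant is the
product of the diagonal terms with $m=0$. \qed

\subsection{Proof of Proposition \ref{prop.sum}}\label{sub.sum}

(a) Choose $n\ge1$ with $|q^{n-1}c_\beta/c_\alpha|\le1$ for all $\alpha,\beta$.
Let $\bF_0$ be a truncation of $\hat\bF$, and define $\Xi$ by
$\bF_0(qX)^{-1}P\bF_0=J(1+\Xi)$. If the truncation is long enough, then $\bF_0$
is invertible over $\calS$. Moreover $\bF_0^{-1}\hat\bF\equiv1$ and $\Xi\equiv0$
modulo $X^n$.

Split a matrix as $Z=Z_++Z_-$, where $Z_+$ consists of the entries with
$\mu_\alpha\le\mu_\beta$. Put $\sigma Z=J^{-1}Z(qX)J$. Consider the equation
\begin{equation}\label{eq.fix}
Z=(\sigma Z_+)(1-Z_-)-\Xi\,(1+Z_+)
\end{equation}
for bounded holomorphic matrices on $|X|<\epsilon<1$ that are divisible by
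$X^n$. Use the largest supremum of an entry as the norm. By Schwarz's lemma,
$\|\sigma Z_+\|\le|q|\,\|Z\|$. Also $\|\Xi\|\to0$ as $\epsilon\to0$. So for small
$\epsilon$ the right side is a contraction of a small ball, and \eqref{eq.fix}
has a solution.

Equation \eqref{eq.fix} says that $(1+\Xi)(1+Z_+)=(1+\sigma Z_+)(1-Z_-)$. So
$G=\bF_0(1+Z_+)$ gives $P_1=J(1-Z_-)$. The matrix $\hat U=G^{-1}\hat\bF$
satisfies $\hat U\equiv1$ modulo $X^n$ and $\sigma\hat U=(1-Z_-)\hat U$.

Let $\mu_\alpha\le\mu_\beta$ and use induction on $\mu_\alpha$. Then
$(Z_-\hat U)_{\alpha\beta}=0$, so the entry $(\hat U-1)_{\alpha\beta}$ is fixed
by $\sigma$. Its lowest term, and the choice of $n$, show that it vanishes.

(b) Since $P_1=\hat U(qX)J\hat U^{-1}$, the matrix $J^{-1}P_1$ is unipotent. Put
$Y=X/X_0$ and $\theta(Y)=(Y;q)_\infty(q/Y;q)_\infty$, so that
$\theta(qY)=-\theta(Y)/Y$. For $k=\mu_\alpha-\mu_\beta\ge0$ write
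$U_{\alpha\beta}=\theta^{-k}V_{\alpha\beta}$. The condition on poles says that
$V_{\alpha\beta}$ is holomorphic in a punctured disc. For $k>0$ the equation
becomes
\begin{equation}\label{eq.div}
V_{\alpha\beta}(qY)-c_{\alpha\beta}V_{\alpha\beta}(Y)=
\frac{1}{(-Y)^kJ_{\beta\beta}}\sum_{\mu_\beta\le\mu_{\alpha'}<\mu_\alpha}
(P_1)_{\alpha\alpha'}\,\theta^{\mu_\alpha-\mu_{\alpha'}}V_{\alpha'\beta}.
\end{equation}
By induction on $k$ it has a unique solution: divide the coefficient of $Y^m$ on
the right by $q^m-c_{\alpha\beta}$. By \eqref{eq.adm}, these divisors are bounded
away from $0$.

(c) Two factorizations in (a) differ by a convergent unipotent matrix. This
matrix carries one solution in (b) to the other, so $GU$ is unchanged. The
uniqueness in (b) holds column by column, which gives the statement on convergent
columns. The equation $\bF=P^{-1}\bF(qX)J$ extends $\bF$ to $\BC^*$. \qed

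\smallskip
The data depend holomorphically on $q^{1/D}$ and $e^{2\pi bu/D}$. The contraction
is locally uniform in these variables, and locally only finitely many divisors
$q^m-c_{\alpha\beta}$ can vanish. So $\bF$ is meromorphic in them, as stated in
the introduction.

\subsection{Proof of Theorem \ref{thm.1}}

Let $\bE(z)$ be the block diagonal matrix with blocks
$\big(E_\kappa(u_z)e^{-2\pi iB_\kappa(\gamma,\gamma')}\big)_{\gamma,\gamma'}$. It
is invertible, because the pairings are nondegenerate. By Lemma
\ref{lem.rec}(b), applied to $w$ and to $w'$, it suffices to prove that
$\bI=\bF\bE\ti\bF^T$. Equivalently, we must show that
$$
\mathbf R=G^{-1}\,\bI\,(\ti G^T)^{-1}-U\bE\ti U^T
$$
vanishes on the sector where $|X|$ and $|\ti X|$ are small. This sector is stable
under both shifts, and it contains the right end of every horizontal strip. On it,
$$
\mathbf R(z-ib)=P_1\mathbf R(z),\qquad
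\mathbf R(z+ib^{-1})=\mathbf R(z)\ti P_1^T .
$$
The exponents on the $\tq$ side are $-\mu_\alpha$. So $\ti U^T$ and $\ti P_1^T$
are triangular in the same sense as $U$ and $P_1$.

Suppose that $\mathbf R\ne0$. Take a nonzero entry $f=\mathbf R_{\alpha\beta}$
with $k=\mu_\alpha-\mu_\beta$ minimal. By triangularity,
\begin{equation}\label{eq.pure}
f(z-ib)=c_\alpha X^{\mu_\alpha}f(z),\qquad
f(z+ib^{-1})=\ti c_\beta\ti X^{-\mu_\beta}f(z).
\end{equation}

{\em Case $k\le0$.} By Proposition \ref{prop.I}(c), $G^{-1}\bI(\ti G^T)^{-1}$ is
asymptotic to $\hat U\bE\hat{\ti U}{}^T$. This matrix and $U\bE\ti U^T$ both have
$(\alpha,\beta)$ entry $\bE_{\alpha\beta}$. So $f$ decays faster than any
exponential in each horizontal strip.

Choose $z_1$ with $f(z_1)\ne0,\infty$. Put $z^{(m)}=z_1-imb+inb^{-1}$, where
$n=\lfloor|b|^2m\rfloor$. Then $\Im z^{(m)}$ is bounded and $\Re z^{(m)}\asymp m$.
We have $\log|q|=|b|^4\log|\tq|=-2\pi\Im b^2$, so \eqref{eq.pure} gives
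$$
\log|f(z^{(m)})|=\tfrac12\mu_\alpha m^2\log|q|-\tfrac12\mu_\beta n^2\log|\tq|+O(m)
=-\pi k\,m^2\Im b^2+O(m).
$$
This contradicts the decay.

{\em Case $k>0$.} Far to the right in a horizontal strip, $\bI$ has no poles.
There the poles of $f$ lie in $z_0+\Omega$ and have order at most $k$, by
Proposition \ref{prop.sum}(b) for $U$ and $\ti U$. Write $\beta=(\kappa,\gamma)$
and put $f_1=f\,\theta(X/X_0)^k/E_\kappa(u_z)$. Then $f_1$ is holomorphic on a
period parallelogram of $\Omega$. By \eqref{eq.pure},
$$
f_1(z+ib^{-1})=f_1(z),\qquad f_1(z-ib)=c_{\alpha\beta}f_1(z).
$$
So $f_1$ is a holomorphic function of $X\in\BC^*$ with
$f_1(qX)=c_{\alpha\beta}f_1(X)$. Since $c_{\alpha\beta}\notin q^\BZ$, all its
Laurent coefficients vanish. This is again a contradiction, and \eqref{eq.main}
follows.

Equation \eqref{eq.main} bounds the rank of $(\calI_{w,w'})$ by $r$. The minor
$\det\bI=\det(\bF\bE\ti\bF^T)$ is not identically zero, so the generic rank
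is $r$.

It remains to locate the poles. Since $X$ is invariant under $z\to z+ib^{-1}$, we
have for every $n$ the identity of row vectors
\begin{equation}\label{eq.poles}
\big(F_\beta(w;X)\big)_\beta=\Big(\big(\calI_{w,w_\alpha}(u_z)\big)_\alpha\,
(\bE\ti\bF^T)^{-1}\Big)\Big|_{z\to z+inb^{-1}} .
\end{equation}
For large $n$ the variable $\ti X$ is small. There $\ti\bF^{-1}$ has poles only
in $z_0+\Omega$, of order at most $\mu=\max\mu_\alpha-\min\mu_\alpha$. This has
two consequences.
\begin{itemize}
\item[(P1)] Every pole of $F_\beta(w;X)$ in $\BC^*$ has order at most $N+\mu$.
\item[(P2)] At a pole $z\notin z_0+\Omega$, some $\calI_{w,w'}(u_z)$ has a pole
in $z+ib^{-1}\BZ$.
\end{itemize}
The symmetric statements hold for $\ti F$. By (P2) and Proposition
\ref{prop.I}(a), all terms of \eqref{eq.main} are regular at $z=0$ if no
$\pi_v(u)$ lies in $\Omega$. \qed

\subsection{Proof of Theorem \ref{thm.2}}

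We treat $F$; the proof for $\ti F$ is the same.

(b) By Proposition \ref{prop.I}(b), each $\pi_v(u)$ is a negative multiple of
$c_b$. So its first coordinate in the real basis $ib,ib^{-1}$ is negative. This
coordinate does not change when we add an element of $ib^{-1}\BZ^{2N}$ to $u$.
Hence $\calI_{0,w'}(u_z)$ is regular on $ib^{-1}\BZ$, and (P2) applies.

(a) Choose an even integer $D$, and put $t=q^{1/D}$, $\zeta=e^{2\pi i/D}$ and
$O=\BZ[\zeta]$. We take $D$ so divisible that all the monomials that occur lie in
$\zeta^\BZ t^\BZ$, and that $z_0$ and all poles of the $\calI_{w,w'}(u_z)$ lie in
$D^{-1}\Omega$. The sum is unchanged if we multiply $X_0$ by $q^L$. We do so,
with $L$ a large integer, and keep $Y=X/X_0$. Put $\Theta=\theta(Y^D)^{N+\mu}$ and
$W=\Theta F_\beta(w;X)$.

{\em Step 1: near $Y=0$.} Let $\calA$ be the ring of series
$\sum_{m\in\BZ}e_m(t)Y^m$, with $e_m\in O((t))$, such that
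\begin{itemize}
\item $\ord e_m$ is bounded below, and $\ord e_m/|m|\to\infty$ as $m\to-\infty$;
\item for each $R<1$, the double series converges absolutely when $0<|t|\le R$
and $Y\neq0$ is small enough in terms of $R$.
\end{itemize}
We claim that $W$ and the entries of $\Theta\bF$ lie in $\calA$.

In Section \ref{sub.sum}, one $n$ works for all $t$. For large $L$, the
$s_\alpha(w)$ lie in $\calA$, and the entries of $\Xi$ lie in
$\calA\cap Y^nO[[t,Y]]$. The iteration of \eqref{eq.fix}, starting from $0$,
converges uniformly for $|t|\le R$ and small $|Y|$. It also converges
$(t,Y)$-adically, because $\sigma$ raises the order of $Z_+$ in $t$. So $G$ and
$P_1$ have entries in $\calA$.

In \eqref{eq.div} we have $c_{\alpha\beta}=\zeta^jt^s$ with $D\nmid s$. Hence
$(q^m-c_{\alpha\beta})^{-1}\in t^{-s}O[[t]]$, with coefficients of modulus at
most $1$. So the division preserves $\calA$. Finally, $\theta(Y)$ and
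$\theta(Y^D)/\theta(Y)$ lie in $\calA$, by their product formulas. The claim
follows. Write $W=\sum e_m(t)Y^m$.

{\em Step 2: on $\BC^*$.} The zeros of $\theta(Y^D)$ are the points of
$D^{-1}\Omega$. By (P1) and (P2), $W$ is holomorphic in $Y\in\BC^*$ for each
fixed $t$ with $0<|t|<1$.

Fix $a\in\BN$ and $|t_0|<1$, and put $Y=q^{-a}Y'$. Iterating
$\bF=P^{-1}\bF(qX)J$ expresses $W$ as an $\calS$-linear combination of the
entries of $(\Theta\bF)(q^kY)$. Let $Y'$ range over a compact annulus and take
$k$ large. By Step 1, these entries become holomorphic near $t=t_0$ after
multiplication by a power of $t$.

The denominators of the coefficients are polynomials in $Y'$ with constant
term $1$. After multiplication by the right power of $t$, they are holomorphic at
$t_0$ and do not vanish identically there. So there are arbitrarily large and
arbitrarily small radii $R'$ such that, for some integer $l$, the function $t^lW$
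is bounded for $|Y'|=R'$ and $t$ near $t_0$. Cauchy's estimate gives
$$
|t^lq^{-am}e_m(t)|\ll R'^{-m},
$$
uniformly in $m$ and in $t\ne0$ near $t_0$.

For $t_0\neq0$ and $a=0$, this shows that $\sum e_mY^m$ converges locally
uniformly on $\{0<|t|<1\}\times\BC^*$. For $t_0=0$ it shows that
$\ord e_m\ge aDm-l$. Since $a$ is arbitrary, $\ord e_m/m\to\infty$ as
$m\to+\infty$.

Therefore each sum $\sum_mm^ke_m(t)X_0^{-m}$ converges both in $O((t))$ and
locally uniformly on $0<|t|<1$. Up to rational factors, these sums are the Taylor
coefficients of $W$ at $s=0$, where $X=e^{-s}$. Up to a monomial and a power
of $X$, the function $\Theta$ is a power of
$(1-X^D)(qX^D;q)_\infty(qX^{-D};q)_\infty$. So the Laurent coefficients of
$F_\beta(w;e^{-s})$ lie in $\BQ\otimes O((t))$ and converge for $0<|t|<1$.

{\em Step 3: conjugates.} Consider an automorphism $\zeta\mapsto\zeta^a$; here
$a$ is odd and prime to $\mathsf p$. Let $u^*$ and $z_0^*$ be obtained from $u$
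and $z_0$ by multiplying their $ib^{-1}$-coordinates by $a$. Then $z_0^*$ is
admissible for $u^*$.

The automorphism carries $J$, $X_0$ and $\hat F_{\kappa,\gamma}$ to the
corresponding objects for $(u^*,z_0^*)$, except that $\hat F_{\kappa,\gamma}$
acquires the constant factor $e^{-2\pi iB_\kappa(\gamma,(a-1)h)}$. Scaling the
columns of $\hat\bF$ by constants commutes with summation. Step 1 obtains the
$e_m$ by ring operations and adic limits, and these commute with the automorphism.

So Step 2, applied to $(u^*,z_0^*)$, shows that all Galois conjugates of our
series converge. Hence their coordinates in a $\BZ$-basis of $O$ converge too.
\qed

\subsection{Proof of Corollary \ref{cor.1}}

For rational $u$, the factor $E_\kappa(u)$ is an algebraic number times rational
powers of $q$ and $\tq$. If $u\in c_b\BQ^{2N}$, put $z=0$ in \eqref{eq.main}, use
Theorem \ref{thm.2}, and carry out the sum over $\gamma'$.

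In general, take the constant term of \eqref{eq.main} in $s=2\pi z$. We have
$X=e^{-bs}$ and $\ti X=e^{-s/b}$. The Taylor coefficients of
$E_\kappa(u_z)/E_\kappa(u)$ lie in $\BQ[b^{\pm1},(2\pi i)^{-1}]$. By Theorem
\ref{thm.2}(a) we obtain a finite sum of the required form, apart from powers of
$b$ and $(2\pi i)^{-1}$. These are absorbed by the transformation laws of the
Dedekind function $\eta$ and the Eisenstein series $\mathcal E_2$:
$$
b=e^{\frac{\pi i}4}\,\frac{\eta(\tq)}{\eta(q)},\qquad
\frac{12}{2\pi i}=b^{-2}\mathcal E_2(\tq)-b^2\mathcal E_2(q).
$$
This completes the proof. \qed

\section{An application: a state integral with divergent Nahm sums}

We prove Proposition \ref{prop.ex}. Here $N=d=2$, $M$ is the identity and
$Q=\left(\begin{smallmatrix}0&-2\\-2&0\end{smallmatrix}\right)$. The map
$(y,p)\mapsto p-Qy$ identifies $\BZ^4/\Lambda_\BZ$ with $\BZ^2$. It sends
$v_1,v_2,v_3$ to $(0,-2)$, $(1,2)$, $(-1,0)$ in the first pair, and to $(-2,0)$,
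$(2,1)$, $(0,-1)$ in the second.

If $\xi$ maps into the negative quadrant, then $\calK=\{(3,3),(1,1)\}$. The two
groups have orders $1$ and $4$, so $r=5$. Write $u_z=(y,p)$ and
$X_j=e^{-2\pi b(p-Qy)_j}$. For $w=0$ the five series are
$$
\sum_{m\in\BN^2}\frac{q^{-2(m_1+\frac12)(m_2+\frac12)}}{(q)_{m_1}(q)_{m_2}}
X_1^{m_1+\frac12}X_2^{m_2+\frac12},\qquad
\sum_{m\equiv\gamma\ (2)}\frac{q^{\frac12(m_1^2+m_1m_2+m_2^2)}}
{(q)_{m_1}(q)_{m_2}}X_1^{\frac{m_2}2}X_2^{\frac{m_1}2}.
$$
The first is the $q$-part of the sum of residues, and its terms are unbounded.

For any $\kappa$, the $m$-th term of \eqref{eq.F} has size
$|q|^{\frac12\mathsf Q(m)+O(|m|)}$, where
$\mathsf Q(m)=\sum_{\kappa_j=1}m_j^2-B_\kappa(\mathbf m,\mathbf m)$. The $m$-th
term of the series in $\tq$ has size
$|\tq|^{\frac12(m_1^2+m_2^2-\mathsf Q(m))+O(|m|)}$. The subspaces $L_{(1,3)}$ and
$L_{(3,1)}$ are not transverse to $\Lambda$. Up to symmetry, the other cases are
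$$
\begin{array}{c|c}
\kappa&\mathsf Q(m)\\ \hline
(3,3)&-4m_1m_2\\
(2,2)&\frac13(4m_1m_2-m_1^2-m_2^2)\\
(1,2)&\frac34m_1^2-m_1m_2\\
(1,1)&m_1^2+m_1m_2+m_2^2\\
(3,2)&(2m_1+m_2)^2
\end{array}
$$
In the first three cases $\mathsf Q$ takes a negative value on $\BN^2$. In the
last two, $m_1^2+m_2^2-\mathsf Q$ does. So every $\kappa$ that can belong to
$\calK$ contributes a sum with unbounded terms. \qed

\end{document}
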